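\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\hP}{\widehat{\mathbb P}}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\bn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
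\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\eq}{eq}

\begin{document}

\title[The conformal dimension of Brownian motion in $\R^3$]{The conformal dimension of three-dimensional Brownian motion is one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The trace of Brownian motion in $\R^3$ is a random continuum of Hausdorff dimension $2$ which contains loops at every location and every scale. The conformal dimension of a metric space measures how far its Hausdorff dimension can be lowered by a quasisymmetric change of metric. We prove that the conformal dimension of the trace is almost surely $1$, the smallest value possible for a continuum. The main step is to show that, at resolution $\eps$, all crossings of an annulus by the trace can be cut with $\eps^{-o(1)}$ balls, and that such cuts can be spread over polynomially many locations. We find the cuts by exploring a level set of a Gaussian free field coupled with the path.
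\end{abstract}

\maketitle

\tableofcontents

\setlength{\parindent}{0pt}
\setlength{\parskip}{0.5\baselineskip plus 1pt minus 1pt}

\section{Introduction}

Let $W$ be a standard Brownian motion in $\R^3$. Its \emph{trace} $W[0,1]$, equipped with the Euclidean metric, is the scaling limit of the range of simple random walk on $\Z^3$ and has Hausdorff dimension $2$ \cite{MP10}. Three is the largest dimension in which Brownian motion intersects itself \cite{DEK50}, and it does so during every time interval. The trace also has cut points \cite{Bur89}. Their dimension is given by an intersection exponent \cite{Law96a} whose value is unknown, since the exact methods of the planar theory have no counterpart in space. For recent work on distances and resistances in the trace, see \cite{BH26,Shi26}.

Following \cite{TV80}, we call a homeomorphism $f$ between metric spaces $(X,d)$ and $(X',d')$ \emph{quasisymmetric} if, for some homeomorphism $H$ of $[0,\infty)$,
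\[
 d(x,y)\le t\,d(x,z)\quad\Longrightarrow\quad d'(f(x),f(y))\le H(t)\,d'(f(x),f(z))
\]
for all $x,y,z\in X$ and $t>0$. Pansu's \emph{conformal dimension} \cite{Pan89} of $X$ is the infimum of the Hausdorff dimensions of the images of $X$ under such mappings. It is monotone under inclusion, and it is at least $1$ if $X$ is connected and has more than one point. We refer to \cite{MT10} for an overview.

The study of this invariant for random spaces is recent. Rossi and Suomala \cite{RS21} showed that the dimension of fractal percolation can always be lowered. Binder, Hakobyan and Li \cite{BHL25} showed that the dimension $3/2$ of the graph of linear Brownian motion cannot. Miller and Tian proved that the Brownian sphere \cite{MT26a} and the Brownian tree \cite{MT26b} have conformal dimensions $2$ and $1$, respectively. We determine the conformal dimension of the Brownian path in space.

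\begin{theorem}\label{thm:main}
Almost surely, the trace $W[0,1]$ of Brownian motion in $\R^3$ has conformal dimension~$1$.
\end{theorem}

Conformal dimension $1$ is usually a consequence of having small cuts. In a tree, one point separates any two others. This underlies both \cite{MT26b} and Kinneberg's theorem on quasiconformal trees \cite{Kin17}. More generally, Carrasco Piaggio \cite{Car14} obtained conformal dimension $1$ for doubling, linearly connected spaces in which every annulus can be cut by a bounded number of points.

The Brownian trace satisfies no such uniform condition: by Blumenthal's zero-one law, it is as dense as one likes in some arbitrarily small balls. Nor do its cut points settle the matter. An annulus is crossed by several strands of the path, which intersect one another, and a cut point of one strand may be bypassed along the others. An attempt to cut them all fails with positive probability at each scale, and there is no small parameter with which to control the failures. Our main estimate says that small cuts exist nonetheless. An \emph{$\eps$-chain} is a finite sequence of points whose consecutive distances are less than $\eps$.

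\begin{theorem}\label{thm:barrier}
Let $W$ start from $0$ and fix $\kappa>0$. Almost surely, for all sufficiently small $\eps\in\{2^{-n}:n\in\N\}$, there is a measure $\theta$ on $\R^3$ with the following properties. Its total mass is at most $\eps^{-\kappa}$. It gives mass at most $\eps^{1/7}$ to every ball of radius $\eps$. It gives mass at least $1$ to the closed $50\eps$-neighborhood of every $\eps$-chain in $W[0,\infty)$ from $\{|x|<1\}$ to $\{|x|>2\}$.
\end{theorem}

The bound on the total mass implies that at most $\eps^{-o(1)}$ crossing chains can stay at mutual distance greater than $100\eps$. Together with the bound on balls, it implies that the discrete $p$-modulus of the crossing chains decays polynomially in $\eps$ for \emph{every} $p>1$.

We prove Theorem~\ref{thm:barrier} for a random walk crossing an annulus of size $R$ (Section~\ref{sec:cut}). We add the square of an independent Gaussian free field to twice the occupation time of the walk. Starting from the inner ball, we then explore the region $\cS$ in which this sum exceeds a threshold slightly larger than $1/R$. Dynkin's isomorphism has two consequences. First, $\cS$ does not reach the outer sphere. Second, the excursions of the walk away from $\cS$ are no more numerous than those of a Poisson process whose intensity is the threshold. A ball of radius $r$ has capacity of order $r$, so small excursions are sparse and the large ones do not connect to them. It therefore suffices to cut the few large excursions where they come near $\cS$. This cut depends on the auxiliary field, and averaging over the field produces $\theta$.

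Several ingredients of this argument are borrowed. The use of the free field along the edges of a graph to control random walk paths is due to Lupu \cite{Lup16}. The martingale in Lemma~\ref{lem:confine} comes from \cite{LW18,DW20,DPR22}. Lemma~\ref{lem:domination} is a one-sided form, for a single walk, of the spatial Markov property of loop soups \cite{Wer16}.

To deduce Theorem~\ref{thm:main}, we use the method of hyperbolic fillings \cite{Car13}, as in \cite{MT26a,MT26b}. The required weight function is built in Section~\ref{sec:weight}. We show that around every point the conclusion of Theorem~\ref{thm:barrier} holds at all but a small fraction of the scales. The rest is a deterministic count, in the spirit of mean porosity \cite{KR97}. We do not address whether the conformal dimension is attained.

\section{Background}

\subsection{Notation}

We write $B_r(x)$ for the open Euclidean ball, $N_r(P)$ for the closed $r$-neighborhood of a set $P$, and $[a,b]_\Z=[a,b]\cap\Z$. A path or chain is identified with its range when we speak of diameters, distances or neighborhoods. The letters $c$ and $C$ denote positive constants whose values may change from line to line. They never depend on the parameters $R$, $\eps$, $\alpha$ and $n$.

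\subsection{Random walk and the Gaussian free field}

\subsubsection{The subdivided lattice}

Let $R$ be a large even integer. Divide each edge of $\Z^3$ into $R$ edges of equal length, each with conductance $R$, and call the resulting graph $\cG\subset\R^3$. Let $X$ be the continuous-time random walk on $\cG$ that crosses each edge at rate $R$. Deleting the time that $X$ spends outside $\Z^3$ gives a simple random walk $Y$ on $\Z^3$ that crosses each edge at rate $1$.

Let $g(x,y)$ be the expected time that $X$ spends at $y$ when started from $x$. On $\Z^3$ this is the Green function of $Y$, so there $g(x,y)\asymp(1+|x-y|)^{-1}$. For a finite set $F$ of vertices, the equilibrium measure $\eq_F$ is the measure on $F$ with $\sum_y g(x,y)\eq_F(y)=1$ for $x\in F$. Its total mass is the capacity $\capa(F)$. We use three standard estimates, valid for all $r$ larger than an absolute constant (cf.~\cite[Chapter~6]{LL10}).
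\begin{enumerate}
\item[(P1)] A connected subset of $\Z^3$ with diameter at least $r$ has capacity at least $cr/\log r$.
\item[(P2)] If $w\in\cG$ and $F\subset\Z^3\cap B_{6r}(w)$, then $X$ started from $w$ hits $F$ before leaving $B_{20r}(w)$ with probability at least $c\capa(F)/r$.
\item[(P3)] The effective conductance in $\cG$ between $B_r(x)$ and the complement of $B_{2r}(x)$ is at most $Cr$.
\end{enumerate}
For (P1), choose one point of the set on each of $cr$ parallel lattice planes and bound the energy of the uniform measure on these points. For (P2), use the last-exit decomposition and the fact that the Green function of $B_{20r}(w)$ is at least $c/r$ on $B_{6r}(w)$. For (P3), use a test function with Lipschitz constant $1/r$.

Throughout, $L$ and $L_1$ denote lengths with
\[
 (\log R)^2\le L\le3(\log R)^2,\qquad L_1=R^{1/10}.
\]
We say that a set $F\subset\cG$ is \emph{thick at $y$} if, for every vertex $w$ with $|w-y|\le L$, the walk $X$ started from $w$ and stopped on hitting $F$ leaves $B_{L_1}(y)$ with probability at most $R^{-\beta}$. Here $\beta$ is the constant in the next lemma, which is a version of an estimate of Lawler \cite{Law96b}.

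\begin{lemma}\label{lem:beurling}
There is an absolute constant $\beta>0$ such that the following holds for large $R$. With probability at least $1-R^{-10}$, the range of $Y$, started from $0$ and stopped on leaving $B_{L_1/2}(0)$, is thick at $0$.
\end{lemma}

\begin{proof}
Put $\rho_i=100^iL$, and let $n$ be maximal with $\rho_{n+1}\le L_1$. Then $n\ge(\log R)/50$. For $i\in[1,n]_\Z$, let $F_i$ be the range of $Y$ from its first exit from $B_{\rho_i}(0)$ until it has moved a further distance $\rho_i$. The capacities of these sets are independent.

For every $q>0$ there is $c(q)>0$ with $\PP[\capa(F_i)<c(q)\rho_i]\le q$. Indeed, the first $m=\lfloor\delta\rho_i^2\rfloor$ steps belong to $F_i$ with probability at least $1-C\delta$, and their empirical measure has expected energy at most $Cm^{-1/2}$. Fix an absolute constant $q$ so small that $2^nq^{n/2}\le R^{-10}$. With probability at least $1-R^{-10}$, at least $n/2$ indices then satisfy $\capa(F_i)\ge c(q)\rho_i$.

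By (P2), for each such index an independent walk hits $F_i$ between its exits from $B_{\rho_i}(0)$ and $B_{\rho_{i+1}}(0)$ with conditional probability at least some $c>0$. So it escapes with probability at most $(1-c)^{n/2}\le R^{-\beta}$.
\end{proof}

\subsubsection{The Gaussian free field}

Let $\phi$ be the centered Gaussian field on $\cG$ with covariance $g$. We have $\operatorname{Var}\phi(x)\ge c$ for all $x$, and $\operatorname{Var}(\phi(x)-\phi(y))\le1/R$ for adjacent $x,y$. Define a measure on paths of finite duration by
\[
 \mu_{x,y}=\int_0^\infty\PP_x\big[X|_{[0,t]}\in\cdot\,,\ X_t=y\big]\,dt .
\]
Its total mass is $g(x,y)$. We write $\ell^\omega(x)$ for the time that a path $\omega$ spends at $x$. The following is Dynkin's isomorphism theorem \cite{BFS82,Dyn84}.

\begin{lemma}\label{lem:dynkin}
Let $z_1,\dots,z_{2k}\in\cG$, and let $F$ be a bounded measurable function of finitely many coordinates. Then
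\[
 \EE\Big[F(|\phi|)\prod_{i=1}^{2k}\phi(z_i)\Big]
 =\sum_{\Pi}\int\EE\Big[F\Big(\big(\phi^2+2\textstyle\sum_{\{a,b\}\in\Pi}\ell^{\omega_{ab}}\big)^{1/2}\Big)\Big]\displaystyle\prod_{\{a,b\}\in\Pi}\mu_{z_a,z_b}(d\omega_{ab}),
\]
where the sum is over all pairings $\Pi$ of $[1,2k]_\Z$.
\end{lemma}

For $F(u)=\exp(-\frac12\sum_x\lambda_xu(x)^2)$ with $\lambda_x\ge0$, this is Wick's formula for the field tilted by $F(|\phi|)$, whose covariance is $\int e^{-\sum_z\lambda_z\ell^\omega(z)}\mu_{x,y}(d\omega)$. The general case follows by uniqueness of Laplace transforms.

\begin{lemma}\label{lem:confine}
Fix $\gamma\in(0,1)$ and put $h=R^{(\gamma-1)/2}$. For large $R$, the probability that $|\phi|>h$ at all vertices of some path from $B_{6R/5}(0)$ to the complement of $B_{3R/2}(0)$ is at most $\exp(-R^{\gamma/2})$.
\end{lemma}

\begin{proof}
Let $U=\cG\cap B_{2R}(0)$. For $S\subset U$, put $Z_S=\sum_y\eq_S(y)\phi(y)$, which has variance $\capa(S)$. Both $Z_S$ and $Z_U$ have covariance $1$ with $\phi(x)$ for every $x\in S$. Hence $Z_U-Z_S$ is independent of $\phi|_S$, and
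\[
 \exp\big(\lambda Z_S-\tfrac12\lambda^2\capa(S)\big)=\EE\big[\exp\big(\lambda Z_U-\tfrac12\lambda^2\capa(U)\big)\,\big|\,\phi|_S\big],\qquad\lambda\in\R .
\]
For $x\in U$, let $S_x$ consist of $x$, the cluster of $x$ in $\{\phi>h\}\cap U$, and the neighbors in $U$ of that cluster. The event $\{S_x=S\}$ is determined by $\phi|_S$. Summing over $S$ gives $\EE\exp(\lambda Z_{S_x}-\frac12\lambda^2\capa(S_x))=1$.

Let $E$ be the event that $|\phi(x)-\phi(y)|\le h/2$ for all adjacent $x,y\in U$. Then $\PP[E^c]\le CR^4e^{-R^\gamma/8}$. On $E\cap\{\phi(x)>h\}$ we have $\phi\ge h/2$ on $S_x$, so that $Z_{S_x}\ge\frac h2\capa(S_x)$. Taking $\lambda=h/2$, we obtain
\[
 \PP\big[E,\ \phi(x)>h,\ \capa(S_x)\ge t\big]\le e^{-h^2t/8}.
\]
On $E$, the sign of $\phi$ is constant along a path as in the statement, stopped when it leaves $B_{3R/2}(0)$. Its vertices in $\Z^3$ form a connected set of diameter at least $R/4$. By (P1) we may take $t=cR/\log R$. A union bound over $x$ and over the two signs finishes the proof.
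\end{proof}

\subsection{Hyperbolic fillings}

We use the following construction of quasisymmetrically equivalent metrics. It is the lemma in \cite[Section~2.3.2]{MT26b}, which rests on \cite[Section~5]{MT26a} and on the work of Carrasco Piaggio \cite{Car13}, specialized to subsets of $\R^3$.

\begin{lemma}\label{lem:filling}
Let $\cX\subset B_1(0)$ be a continuum containing $0$, let $\alpha>0$ be sufficiently small, and let $\eta\in(0,1/2)$. Let $\{0\}=A_0\subset A_1\subset\cdots$, where $A_n$ is a maximal $\alpha^n$-separated subset of $\cX$. Suppose that $\sigma\colon\cX\times\N\to[0,\infty)$ is \emph{admissible}, in the sense that
\begin{equation}\label{eq:adm}
 \sum_{i=0}^N\sigma(x_i,n)\ge1\quad\text{for every $8\alpha^n$-chain $x_0,\dots,x_N$ in $\cX$ with }|x_0-x_N|\ge\tfrac12\alpha^{n-1}.
\end{equation}
Then there are a metric $D$ on $\cX$ and a constant $C_\sigma<\infty$ such that the identity from $\cX$ to $(\cX,D)$ is quasisymmetric and, for all $n\in\N$ and $x\in A_n$,
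\[
 \diam_D\big(\cX\cap B_{\alpha^n}(x)\big)\le C_\sigma\prod_{j=1}^n\Big(\eta+2\sup\{\sigma(y,j):y\in\cX,\ |x-y|\le26\alpha^j\}\Big).
\]
\end{lemma}

In \cite{MT26b}, admissibility is required for chains of intersecting balls of radius $4\alpha^n$ that cross an annulus with radii $\alpha^{n-1}$ and $2\alpha^{n-1}$. For $\alpha\le1/16$, the centers of these balls form a chain as in \eqref{eq:adm}.

\section{Cutting the range of a random walk}\label{sec:cut}

Let $\nu$ be the uniform probability measure on $\Z^3\cap[0,R/2)^3$. Fix $\gamma$ with $0<\gamma\le\min(\beta/16,1/1000)$. An $L$-chain is called \emph{crossing} if it starts in $B_{6R/5}(0)$ and ends outside $B_{9R/5}(0)$. The goal of this section is the lattice form of Theorem~\ref{thm:barrier}.

\begin{proposition}\label{prop:lattice}
Fix $T>0$ and start $Y$ from $\nu$. For large $R$, with probability at least $1-R^{-\gamma/2}$, there is a measure $\theta$ on $\R^3$ such that
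\begin{equation}\label{eq:lattice}
 \theta(\R^3)\le R^{17\gamma},\qquad\sup_x\theta(B_L(x))\le R^{-1/7},\qquad\theta(N_{20L}(P))\ge1
\end{equation}
for every crossing $L$-chain $P$ in $Y[0,TR^2]$.
\end{proposition}

We use the parameters
\[
 h=R^{(\gamma-1)/2},\qquad R_1=R^{1-2\gamma},\qquad R_2=R^{1-7\gamma},\qquad M=\lceil(\log R)^3\rceil,
\]
and we always assume that $R$ is large.

\subsection{The explored set}

Put $\phi(\nu)=\sum_x\nu(x)\phi(x)$ and $g(\nu,\nu)=\operatorname{Var}\phi(\nu)\asymp1/R$. Under the probability measure $\hP$, let $X$ be a path of finite duration with law $g(\nu,\nu)^{-1}\sum_{x,y}\nu(x)\nu(y)\mu_{x,y}$, and let $\phi$ be an independent free field. As before, $Y$ is obtained by deleting the time spent outside $\Z^3$. Since $\nu$ is carried by $\Z^3$,
\begin{equation}\label{eq:hatP}
 \hE[F(Y)]=\frac1{g(\nu,\nu)}\,\EE_\nu\int_0^\infty F(Y|_{[0,t]})\,\nu(Y_t)\,dt .
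\end{equation}
Moreover, given $Y$, the pieces of $X$ outside $\Z^3$ have the same conditional law as for the unstopped walk.

Define
\[
 \psi=(\phi^2+2\ell^X)^{1/2}.
\]
Let $\cK$ be the set of vertices that are joined to $B_{6R/5}(0)$ by a path with $\psi>h$ at all its vertices. Let $\cS=\cS(\psi)$ consist of the vertices in $B_{6R/5}(0)$, the vertices of $\cK$, and the neighbors of $\cK$. The set $\cS$ is connected, and the event $\{\cS=S\}$ is determined by $\psi|_S$. In addition,
\begin{equation}\label{eq:boundary}
 \text{if $x\in\cS$ and $\psi(x)>h$, then $x\in\cK$ and all neighbors of $x$ are in $\cS$.}
\end{equation}
A connected set $S$ of vertices is \emph{confined} if $\cG\cap B_{6R/5}(0)\subset S\subset B_{8R/5}(0)$.

An \emph{excursion off $S$} is a nearest-neighbor path which starts in $S$, steps outside $S$ at once, and ends when it first returns to $S$ (it may never do so). Let $\bn_S$ be the measure on excursions that gives weight $R$ to each possible first step and then follows the steps of the random walk. For a finite path $\omega=(\omega_0,\dots,\omega_k)$, put
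\[
 \wt(\omega)=R\prod_{i=1}^{k-1}\frac1{\deg(\omega_i)}.
\]
Then $\bn_S(\{e\})=\wt(e)$ for finite excursions $e$. In particular, the restriction of $\bn_S$ to finite excursions is invariant under reversal.

Under $\hP$, the path $X$ starts and ends in $\cS$. Its part outside $\cS$ therefore consists of finitely many finite excursions off $\cS$, which we call the \emph{excursions of $X$}. We call them distinct if they occur at different times. A vertex is \emph{low} if it is visited by $X$ and $\psi\le h$ there. By \eqref{eq:boundary}, both endpoints of every excursion of $X$ are low.

The next lemma is the key estimate. It bounds the factorial moments of the excursions of $X$ by those of a Poisson process with intensity $h^2\bn_\cS$.

\begin{lemma}\label{lem:domination}
We have $\hP[\cS\text{ is not confined}]\le R^{-1}$. Let $j\in\N$, and for each confined $S$ let $f_S\ge0$ be a function of $j$ excursions off $S$. Then
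\[
 \hE\Big[\one_{\{\cS\text{ is confined}\}}\sum_{e_1,\dots,e_j}f_\cS(e_1,\dots,e_j)\Big]\le h^{2j}\sup_S\int f_S\,d\bn_S^{\otimes j},
\]
where the sum is over ordered $j$-tuples of distinct excursions of $X$.
\end{lemma}

\begin{proof}
For confined $S$, put $\pi(S)=g(\nu,\nu)^{-1}\EE[\phi(\nu)^2\one_{\{\cS(|\phi|)=S\}}]$. Lemma~\ref{lem:dynkin} with $k=1$ gives $\hP[\cS=S]=\pi(S)$. By the Cauchy--Schwarz inequality, $1-\sum_S\pi(S)$ is at most $\sqrt3\,\PP[\cS(|\phi|)\text{ is not confined}]^{1/2}$. The first assertion now follows from Lemma~\ref{lem:confine}.

Fix a confined $S$ and finite excursions $e_1,\dots,e_j$ off $S$, where $e_i$ goes from $a_i$ to $b_i$. We count the ways in which they occur as distinct excursions of $X$ off $S$. Suppose first that they occur in the order $e_1,\dots,e_j$, and that $X$ goes from $x$ to $y$. Removing them leaves $j+1$ paths $\omega_0,\dots,\omega_j$. By the Markov property, the measure $\mu_{x,y}$, summed over such occurrences, induces on these paths the measure
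\[
 \prod_{i=1}^j\wt(e_i)\cdot\mu_{x,a_1}\otimes\mu_{b_1,a_2}\otimes\cdots\otimes\mu_{b_j,y}.
\]
On $S$ we have $\ell^X=\sum_i\ell^{\omega_i}$, and $\{\cS=S\}$ depends only on $\psi|_S$. So the contribution of this order is $\prod_i\wt(e_i)$ times one term in Lemma~\ref{lem:dynkin}, applied to the points $x,y,a_1,b_1,\dots,a_j,b_j$ and to $F(u)=\one_{\{\cS(u)=S\}}$.

Different orders give different pairings, and every pairing contributes a nonnegative amount. Hence the expected number of occurrences on the event $\{\cS=S\}$ is at most
\[
 \frac{\prod_i\wt(e_i)}{g(\nu,\nu)}\,\EE\Big[\phi(\nu)^2\,\one_{\{\cS(|\phi|)=S\}}\prod_{i=1}^j\phi(a_i)\phi(b_i)\Big]\le h^{2j}\pi(S)\prod_i\wt(e_i).
\]
The inequality holds because $a_i$ and $b_i$ have neighbors outside $S$, so that $|\phi|\le h$ at these points by \eqref{eq:boundary}. Multiply by $f_S(e_1,\dots,e_j)$, sum over the excursions and over $S$, and use $\sum_S\pi(S)\le1$.
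\end{proof}

\subsection{Estimates for the excursion measure}

\begin{definition}
Let $S$ be confined and let $e$ be an excursion off $S$.
\begin{itemize}
\item We call $e$ \emph{regular} if, for every $r\in\{L,2L,4L,\dots\}$ with $r\le R$, the set $e\cap N_{4r}(S)$ can be covered by $M$ balls of radius $20r$.
\item We say that $e$ \emph{grazes} $S$ if it is finite and there is a vertex $y$ such that $S$ is thick at $y$, $\dist(e,y)\le L$, and both endpoints of $e$ lie outside $B_{3L_1}(y)$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:excursions}
Let $S$ be confined, $r\in[L,R]$ and $x\in\R^3$.
\begin{enumerate}
\item[(i)] $\bn_S(\diam e\ge r,\ e\cap B_r(x)\ne\emptyset)\le Cr$, and $\bn_S(\diam e\ge r)\le CR^3/r^2$.
\item[(ii)] $\bn_S(e\text{ is not regular})\le R^{-1}$.
\item[(iii)] If $e$ is regular, then $\bn_S(e':L\le\diam e'<r,\ \dist(e,e')<L)\le CMr$.
\item[(iv)] $\bn_S(\diam e\ge R_2,\ e\text{ grazes }S)\le CR^{3-\beta}/R_2^2$.
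\end{enumerate}
\end{lemma}

\begin{proof}
(i) We first show that, for any finite path $\omega$ with at least one step, the number of occurrences of $\omega$ in $e$ has $\bn_S$-integral at most $\wt(\omega)$. If $\omega_0\in S$, then $\omega$ can only occur at the start of $e$, and the claim is clear. Otherwise, by reversal, the initial pieces of excursions that end at $\omega_0$ have total weight $R\deg(\omega_0)\PP_{\omega_0}[X\text{ hits }S]$. The probability of then following $\omega$ is at most $\wt(\omega)/(R\deg(\omega_0))$. This proves the claim.

An excursion of diameter at least $r$ that visits $B_{r/5}(x)$ also visits the complement of $B_{2r/5}(x)$. It thus contains a path from one of these two sets to the other whose interior vertices lie in neither. The total weight of such paths is twice the effective conductance between the sets, which is at most $Cr$ by (P3). Covering $B_r(x)$ by boundedly many balls of radius $r/5$ gives the first bound. Covering $S$ by $C(R/r)^3$ balls of radius $r$ gives the second.

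(ii) Fix one of the scales $r$ in the definition. Mark the starting point of $e$. After marking a vertex $w$, wait until $e$ has left $B_{20r}(w)$, and from that time on mark the first vertex in $N_{4r}(S)$. The balls of radius $20r$ around the marks cover $e\cap N_{4r}(S)$. By (i), the excursions that leave the first ball have mass at most $CR^3$.

Let $w$ be a later mark. Since $S$ is connected and has diameter at least $2R$, the set $S\cap B_{6r}(w)$ contains a connected subset of $\Z^3$ of diameter at least $r/2$. By (P1) and (P2), the excursion ends before leaving $B_{20r}(w)$ with conditional probability at least $c/\log R$. So the excursions with more than $M$ marks have mass at most $CR^3(1-c/\log R)^{M-1}$. Now sum over the $O(\log R)$ scales.

(iii) Let $r'=2^iL<r$, and suppose that $r'\le\diam e'<2r'$ and $\dist(e,e')<L$. Since $e'$ starts in $S$, a point of $e$ that is within distance $L$ of $e'$ lies in $N_{3r'}(S)$. So $e'$ visits one of $M$ balls of radius $21r'$ that depend only on $e$ and $r'$. By (i), such $e'$ have mass at most $CMr'$. Sum over $r'$.

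(iv) Suppose that $\diam e\ge R_2$ and that $e$ grazes $S$, coming within distance $L$ of $y$ at step $t$. Either $e$ has reached distance $R_2/4$ from its starting point by step $t$, or the same is true of the reversed excursion at the corresponding step. By reversal invariance, it suffices to treat the first case.

Let $\tau$ be the first step at distance at least $R_2/4$ from the starting point. By (i), $\bn_S(\tau<\infty)\le CR^3/R_2^2$. Let $\tau'$ be the first step at or after $\tau$ that is within distance $L$ of a vertex at which $S$ is thick, and choose such a vertex $y'$ by a fixed rule. Then $\tau'\le t$. After $\tau'$, the excursion must leave $B_{L_1}(y')$, since otherwise its endpoint would be within distance $2L_1+L<3L_1$ of $y$. By the strong Markov property and thickness, this has conditional probability at most $R^{-\beta}$.
\end{proof}

\subsection{The cut}

An excursion of $X$ is \emph{visible} if its diameter is at least $L$. It is \emph{blue} if it is the last term of a sequence $e_0,\dots,e_j$ of visible excursions of $X$, with $j\ge0$, such that $\diam e_0\ge R_1$ and $\dist(e_{i-1},e_i)<L$ for all $i\in[1,j]_\Z$. Let $G$ be the event that the following hold.
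\begin{enumerate}
\item[(G1)] The set $\cS$ is confined and all excursions of $X$ are regular.
\item[(G2)] At most $R^{16\gamma}$ excursions of $X$ have diameter at least $R_2$, and none of these grazes $\cS$.
\item[(G3)] Every blue excursion has diameter at least $R_2$.
\item[(G4)] Whenever $Y$ visits a vertex $y$ and later leaves $B_{L_1/2}(y)$, the range of $Y$ from that visit until the exit is thick at $y$.
\end{enumerate}

\begin{lemma}\label{lem:G}
We have $\hP[G^c]\le CMR^{-\gamma}$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:domination} and~\ref{lem:excursions}, (G1) fails with probability at most $2R^{-1}$. By the same lemmas, on the event that $\cS$ is confined, the expected number of excursions of diameter at least $R_2$ is at most $Ch^2R^3/R_2^2=CR^{15\gamma}$. The expected number of those that graze $\cS$ is at most $CR^{15\gamma-\beta}\le CR^{-\gamma}$. This takes care of (G2).

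Suppose that (G1) holds and (G3) fails. Take a shortest sequence $e_0,\dots,e_j$ as in the definition of blue for which $\diam e_j<R_2$. Then $j\ge1$, the excursions are distinct and regular, and $e_1,\dots,e_j$ have diameter less than $R_1$. Apply Lemma~\ref{lem:domination}, and integrate out $e_j,\dots,e_1$ in turn using Lemma~\ref{lem:excursions}(iii). The expected number of such sequences is at most
\[
 \sum_{j\ge1}\frac{Ch^2R^3}{R_1^2}\,(CMh^2R_1)^{j-1}\,CMh^2R_2
 =\sum_{j\ge1}CR^{5\gamma}(CMR^{-\gamma})^{j-1}\,CMR^{-6\gamma}\le CMR^{-\gamma}.
\]

For (G4) we use \eqref{eq:hatP}. The heat kernel of $Y$ is at most $Ct^{-3/2}$, so the duration of $Y$ exceeds $R^3$ with $\hP$-probability at most $CR^{-1/2}$. Since $\nu\le CR^{-3}$, the probability that the duration is at most $R^3$ and (G4) fails is at most $CR\cdot\PP_\nu[\text{(G4) fails for }Y|_{[0,R^3]}]$. Outside an event of probability $e^{-R}$, the walk makes fewer than $R^4$ jumps by time $R^3$. So the last expression is at most $CR^{-5}$ by Lemma~\ref{lem:beurling}.
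\end{proof}

On $G$, for each excursion $e$ of diameter at least $R_2$, choose by a fixed rule $M$ balls of radius $20L$ that cover $e\cap N_{4L}(\cS)$. Let $\cC$ be the set of those centers of these balls which lie within distance $5L_1$ of a low vertex. Then $\#\cC\le MR^{16\gamma}$.

\begin{lemma}\label{lem:blocks}
On $G$, every crossing $L$-chain $P$ in the range of $Y$ satisfies $\cC\cap N_{20L}(P)\ne\emptyset$.
\end{lemma}

\begin{proof}
The first point of $P$ is in $\cS$. The last point lies outside $\cS$, on an excursion of diameter at least $R/5$, which is blue. Hence $P$ has consecutive points $y,w$ such that $w\notin\cS$ lies on a blue excursion $e$, while $y$ is either in $\cS$ or on an excursion $e'$ that is not blue. In the latter case $e'$ is not visible, because $\dist(e,e')<L$. In both cases $w\in N_{2L}(\cS)$. By (G3), $\diam e\ge R_2$, so $w$ lies in one of the balls chosen for $e$.

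It remains to show that $B_{4L_1}(w)$ contains a low vertex. Suppose that it does not. Then $y\in\cS$, since otherwise the endpoints of $e'$ would be low vertices within distance $2L$ of $w$. As $y$ is not low, \eqref{eq:boundary} gives $y\in\cK$.

Now follow $X$ from a visit to $y$ until $Y$ leaves $B_{L_1/2}(y)$. This exit does occur, because $Y$ ends in $B_R(0)$ and $|y|\ge6R/5-L$. This piece of $X$ contains no low vertex, so it lies in $\cK$. By (G4), $\cS$ is thick at $y$. The endpoints of $e$ are low, so they lie outside $B_{4L_1}(w)\supset B_{3L_1}(y)$. Thus $e$ grazes $\cS$, which contradicts (G2).
\end{proof}

The next lemma shows that, given $Y$, no location is likely to belong to the cut.

\begin{lemma}\label{lem:low}
For every $x\in\R^3$, we have $\hP[B_{6L_1}(x)\text{ contains a low vertex}\mid Y]\le CR^{-1/5+2\gamma}$.
\end{lemma}

\begin{proof}
A vertex $v$ is low only if $|\phi(v)|\le h$ and $0<\ell^X(v)\le h^2/2$. The first event is independent of $X$ and has probability at most $Ch$. For $v\in\Z^3$ we use only this bound.

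Let $v$ lie at position $i/R$ on an edge of $\Z^3$, where $0<i<R$. For the unstopped walk, consider the time spent at $v$ between the first visit to $v$ and the next visit to $\Z^3$. Given that $v$ is visited, this time is exponential with rate $R/i+R/(R-i)$. It is independent of the path before the first of these two times and of the path from the second one onward. Under $\hP$ the walk is stopped in $\Z^3$, by a rule that involves only $Y$. Hence
\[
 \hP[v\text{ is low}\mid Y]\le Ch^3\Big(\frac Ri+\frac R{R-i}\Big).
\]
Summing over $i$ and over the $CL_1^3$ edges of $\Z^3$ that meet the ball gives the bound $CL_1^3(h+h^3R\log R)\le CR^{-1/5+2\gamma}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lattice}]
Work first under $\hP$, and define the measure
\[
 \theta=2\,\hE\Big[\one_G\sum_{z\in\cC}\delta_z\Bigm|Y\Big].
\]
Its total mass is at most $2MR^{16\gamma}\le R^{17\gamma}$. If $\cC$ meets $B_L(x)$, then $B_{6L_1}(x)$ contains a low vertex. So Lemma~\ref{lem:low} gives $\theta(B_L(x))\le CMR^{-1/5+18\gamma}\le R^{-1/7}$. By Lemma~\ref{lem:blocks}, $\theta(N_{20L}(P))\ge2\hP[G\mid Y]$ for every crossing $L$-chain $P$ in the range of $Y$.

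Let $E$ be the set of paths whose range admits no measure satisfying \eqref{eq:lattice}. We have shown that
\[
 \hP[Y\in E]\le\hP\big[\hP[G\mid Y]<1/2\big]\le2\hP[G^c]\le CMR^{-\gamma}.
\]
Every extension of a path in $E$ is again in $E$. So \eqref{eq:hatP} and the Markov property at time $TR^2$ give
\[
 \hP[Y\in E]\ge\frac{\EE_\nu\big[\one_E(Y|_{[0,TR^2]})\sum_yg(Y_{TR^2},y)\nu(y)\big]}{g(\nu,\nu)}
 \ge\frac c{\log R}\,\PP_\nu\big[Y|_{[0,TR^2]}\in E,\ |Y_{TR^2}|\le R\log R\big].
\]
Since $\PP_\nu[|Y_{TR^2}|>R\log R]\le R^{-1}$, the proposition follows.
\end{proof}

\section{Constructing an admissible weight}\label{sec:weight}

Fix $\kappa\in(0,1)$ throughout this section.

\subsection{Barriers for Brownian motion}

\begin{definition}\label{def:barrier}
Let $K\subset\R^3$, $z\in\R^3$, $r>0$ and $\eps\in(0,1/64]$. An \emph{$\eps$-barrier for $K$ at $(z,r)$} is a measure $\theta$ on the closure of $B_{3r}(z)$ such that
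\[
 \theta(\R^3)\le\eps^{-\kappa},\qquad\sup_x\theta(B_{\eps r}(x))\le\eps^{1/7},\qquad\theta(N_{50\eps r}(P))\ge1
\]
for every $\eps r$-chain $P$ in $K$ from $\{|x-z|<r\}$ to $\{|x-z|>2r\}$.
\end{definition}

Every such chain has a subchain of the same kind in the shell $\{(1-\eps)r\le|x-z|\le(2+\eps)r\}$. So the existence of a barrier depends only on the part of $K$ in this shell, and the condition on the support of $\theta$ can always be met by restriction. A barrier for $K$ is also one for every subset of $K$. By passing to weak limits of barriers, one sees that the compact sets admitting an $\eps$-barrier at $(z,r)$ form a closed set for the Hausdorff distance. The events below are therefore measurable. A \emph{dyadic} $\eps$ is one of the form $2^{-n}$.

\begin{proposition}\label{prop:BM}
Let $K$ be the union of the ranges of finitely many independent Brownian motions in $\R^3$, run for infinite time, whose starting points have absolutely continuous laws. Almost surely, $K$ has an $\eps$-barrier at $(0,1)$ for all sufficiently small dyadic $\eps$.
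\end{proposition}

\begin{proof}
First let $K=W[0,T]$, where $W_0$ is uniform in $[0,1/2)^3$. Given $\eps$, let $R$ be the smallest even integer that is at least $\eps^{-1}(\log(1/\eps))^2$, and put $L=2\eps R$. For small $\eps$ we have $(\log R)^2\le L\le3(\log R)^2$.

Start $Y$ from the coordinatewise integer part of $RW_0$, which has law $\nu$. The coordinates of $Y$ are independent walks whose increments have exponential moments. By the Koml\'os--Major--Tusn\'ady theorem \cite{KMT76}, we may couple $Y$ and $W$ so that, with probability at least $1-1/R$,
\[
 \sup_{t\le T}|RW_t-Y_{R^2t/2}|\le C\log R\le L/4 .
\]
On this event, a chain as in Definition~\ref{def:barrier}, dilated by $R$, is pointwise within distance $L/4$ of a crossing $L$-chain in $Y[0,TR^2]$.

Apply Proposition~\ref{prop:lattice} with $\gamma\le\kappa/18$, and scale the resulting measure by the map $x\mapsto x/R$. Since $20L+L/4\le50\eps R$, this gives an $\eps$-barrier for $K$. The probability of failure is at most $2R^{-\gamma/2}$, which is summable over dyadic $\eps$. So the conclusion holds for $W[0,T]$, for every $T$.

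Now consider $k$ independent motions as in the statement. By transience, it suffices to run them for an arbitrary fixed time $T$. Their joint law is then absolutely continuous with respect to that of the $k$ pieces $W|_{[i(T+1)-T,\,i(T+1)]}$, $i\in[1,k]_\Z$, of a single motion. The first part of the proof applies to the union of these pieces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
We may assume that $\kappa<1$. Proposition~\ref{prop:BM} applies to $W[t,\infty)$ for every rational $t>0$, and almost surely $W[0,t]\subset B_{1/2}(0)$ for some such $t$.
\end{proof}

\subsection{Most scales are good around every point}

From now on $W$ starts from $0$. Let $\cQ_j$ be the set of half-open dyadic cubes of side $2^{-j}$, whose \emph{level} is $j$. Write $z_Q$ for the center of $Q$, and put $r_j=2^{5-j}$. We count a cube among its own ancestors.

\begin{definition}
Let $\eps_0\in(0,1/64]$. A cube $Q\in\cQ_j$ is \emph{good} if $W[0,\infty)$ has an $\eps$-barrier at $(z_Q,r_j)$ for every dyadic $\eps\le\eps_0$, and \emph{bad} otherwise. It is \emph{tainted} if it or one of its $26$ neighbors in $\cQ_j$ is bad.
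\end{definition}

\begin{lemma}\label{lem:scales}
For each $\delta\in(0,1)$ there is a choice of $\eps_0$ such that, almost surely, the following holds for all large $n$. Every cube of $\cQ_n$ that meets $B_1(0)$ has at most $\delta n$ tainted ancestors with levels in $[1,n]_\Z$.
\end{lemma}

\begin{proof}
Fix a cube of $\cQ_n$, with center $y$. By the Borel--Cantelli lemma, it suffices to show that the assertion fails for this cube with probability at most $C2^{-4n}$.

Call $j\in[1,n]_\Z$ tainted if the ancestor of level $j$ is. The centers $z$ of this ancestor and of its neighbors satisfy $|z-y|<r_j/10$. So whether $j$ is tainted is determined by the part of the trace in the first of the shells
\begin{gather*}
 \cW_j=\{r_j/2\le|x-y|\le4r_j\},\qquad\cV_j=\{r_j/4\le|x-y|\le8r_j\},\\
 \cU_j=\{r_j/8<|x-y|<16r_j\}.
\end{gather*}
We discard the at most $7$ levels for which $0\in\cU_j$. For the other levels, a \emph{passage} is a piece of $W$ from a hitting time of $\cV_j$ to the next exit from $\cU_j$, taken successively. Let $k_j$ be the number of passages at level $j$.

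\emph{Step 1: the number of passages.} Record the indices $i\in\Z$ of the successive distinct spheres $\{|x-y|=2^{-i}\}$ that $W$ visits. They form a random walk which steps up with probability $1/3$ and down with probability $2/3$. Each passage starts at a visit of this walk to $[-8,n]_\Z$, and each visit starts at most two passages.

The function $f(i)=\min(2^{i+4},2^{i/2},2^{n/2})$ is superharmonic for this walk. On $[-8,n]_\Z$ it equals $2^{i/2}$, and there one step multiplies it in expectation by at most $2\sqrt2/3$. Hence the number of visits to $[-8,n]_\Z$ exceeds $t\in\N$ with probability at most $2^{(n+8)/2}(2\sqrt2/3)^t$. In particular, for large $n$,
\[
 \PP\Big[\sum_jk_j>200n\Big]\le2^{-4n}.
\]
Put $k=\lceil800/\delta\rceil$. Outside this event, at most $\delta n/4$ levels have $k_j>k$.

\emph{Step 2: the law of a passage.} Let $|z-y|<r_j/10$. Consider a passage conditioned on its two endpoints, and let $x\in\partial\cV_j$ be its starting point. We claim that the law of its intersection with $\cW_j$ is at most $C$ times the corresponding law for a Brownian motion started uniformly in $B_{20r_j}(z)$ and stopped on leaving $\cU_j$.

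To remove the conditioning on the exit point, decompose the path at its first visit to $\partial\cV_j$ after its last visit to $\cW_j$ (or at time $0$ if it misses $\cW_j$). From any point of $\partial\cV_j$, the probability of leaving $\cU_j$ without hitting $\cW_j$ is at least $c$. By Harnack's inequality in $\cU_j$, the exit distribution from that point is at most $C$ times the one from $x$. So the conditioning changes the law of the intersection with $\cW_j$ by a factor of at most $C$. The unconditioned law is a harmonic function of the starting point in $\cU_j\setminus\cW_j$. It is therefore equal to its average over starting points in $B_{r_j/8}(x)$, and the claim follows.

\emph{Step 3: independence across scales.} The shells $\cU_j$, for $j$ in a fixed residue class modulo $7$, are disjoint. Condition on the numbers and endpoints of the passages at these levels and on the pieces of $W$ between them. By the strong Markov property, the passages are then independent, each being a Brownian motion conditioned on its exit point.

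By Step~2 and scaling, a level with $k_j\le k$ is tainted with conditional probability at most $q=27C^kq(\eps_0)$. Here $q(\eps_0)$ is the probability that the union of $k$ independent Brownian traces, started uniformly in $B_{20}(0)$, fails to have an $\eps$-barrier at $(0,1)$ for some dyadic $\eps\le\eps_0$. By Proposition~\ref{prop:BM}, $q\to0$ as $\eps_0\to0$.

Suppose that $n$ is large, more than $\delta n$ levels are tainted, and $\sum_jk_j\le200n$. Then some residue class contains at least $\delta n/14$ tainted levels that were not discarded and have $k_j\le k$. This has probability at most $7\cdot2^nq^{\delta n/14}$, which is at most $7\cdot2^{-4n}$ once $\eps_0$ is small enough.
\end{proof}

\subsection{The weight}

The rest of the section is deterministic. Fix $\eps_0$ and a realization of $W$. Let $\cX$ be the range of $W$ up to its exit from $B_{1/2}(0)$. Let $\Lambda$ be a large even integer, and put
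\[
 \alpha=2^{-\Lambda},\qquad\eta=\alpha^4 .
\]
We assume that $\alpha^{1/2}\le\eps_0$. For $n\in\N$ and $m\in[1,\Lambda]_\Z$, we say that a cube of level $(n-1)\Lambda+m$ has \emph{stage} $n$ and \emph{depth} $m$.

A cube $Q$ of stage $n$ and depth $m\in[8,\Lambda/2]_\Z$ is \emph{selected} if it is good and all its ancestors of stage $n$ with depths in $[8,m-1]_\Z$ are bad. If $j$ is its level, then $\eps=8\alpha^n/r_j=2^{m-\Lambda-2}$ is dyadic and lies in $[\alpha,\alpha^{1/2}]$. Choose an $\eps$-barrier $\theta_Q$ for $W[0,\infty)$ at $(z_Q,r_j)$. It satisfies
\begin{equation}\label{eq:thetaQ}
 \theta_Q(\R^3)\le\alpha^{-\kappa},\qquad\sup_x\theta_Q(B_{8\alpha^n}(x))\le\alpha^{1/14}.
\end{equation}

\begin{definition}
For $x\in\cX$ and $n\in\N$, let
\[
 \sigma(x,n)=\one_{\{x\text{ lies in no selected cube of stage }n\}}+\sum_Q\theta_Q\big(N_{400\alpha^n}(\{x\})\big),
\]
where the sum is over the selected cubes of stage $n$. For $I\in\cQ_{n\Lambda}$, let
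\[
 \varrho(I)=\eta+2\sup\{\sigma(y,n):y\in\cX\cap N_{26\alpha^n}(I)\},
\]
with $\sup\emptyset=0$, and let $b(I)$ be the number of tainted ancestors of $I$ of stage $n$.
\end{definition}

\begin{lemma}\label{lem:admissible}
The function $\sigma$ is admissible.
\end{lemma}

\begin{proof}
Let $P=(x_0,\dots,x_N)$ be a chain as in \eqref{eq:adm}. If $x_0$ lies in no selected cube of stage $n$, then $\sigma(x_0,n)\ge1$. Otherwise, let $Q$ be such a cube and let $j$ be its level. Its depth is at least $8$, so $3r_j<\alpha^{n-1}/2$. Hence $|x_0-z_Q|<r_j$ and $|x_N-z_Q|>2r_j$. By the definition of a barrier, $\sum_i\sigma(x_i,n)\ge\theta_Q(N_{400\alpha^n}(P))\ge1$.
\end{proof}

The next lemma bounds the $p$-energy of the weight, with a discount for each tainted scale.

\begin{lemma}\label{lem:energy}
Let $p\in(1,2)$ and suppose that $\kappa=(p-1)/28$. If $\Lambda$ is large enough, then for all $n\in\N$ and $I'\in\cQ_{(n-1)\Lambda}$,
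\[
 \sum_{I\in\cQ_{n\Lambda},\ I\subset I'}\varrho(I)^p\,2^{-8b(I)}\le\alpha^{\kappa/2}.
\]
\end{lemma}

\begin{proof}
Write $I^+=N_{500\alpha^n}(I)$. Call $I$ \emph{exceptional} if some point of $N_{26\alpha^n}(I)$ lies in no selected cube of stage $n$. The cubes of stage $n$ with depths in $[8,\Lambda/2]_\Z$ that contain such a point are all bad. Each of them is equal or adjacent to an ancestor of $I$. So $b(I)\ge\Lambda/2-7$ for exceptional $I$.

Next let $Q$ be a selected cube of stage $n$, depth $m$ and level $j$, with $\theta_Q(I^+)>0$. For large $\Lambda$,
\[
 \dist(Q,I)\le3r_j+500\alpha^n<2^{7-j}.
\]
The ancestors of $Q$ of stage $n$ with depths in $[8,m-7]_\Z$ are bad, and each of them is equal or adjacent to an ancestor of $I$. So $b(I)\ge m-14$. The bound on the distance also shows that at most $C$ cubes $Q$ of each depth charge a given $I^+$. Likewise, at most $C2^{3m}$ cubes of depth $m$ charge $I^+$ for some $I\subset I'$.

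Thus $\varrho(I)$ is bounded by a sum of at most $C\Lambda$ nonzero terms, and since $p<2$,
\[
 \varrho(I)^p\le C\Lambda\Big(\eta^p+\one_{\{I\text{ is exceptional}\}}+\sum_Q\theta_Q(I^+)^p\Big).
\]
By \eqref{eq:thetaQ} and the bounded overlap of the sets $I^+$, each $Q$ satisfies
\[
 \sum_I\theta_Q(I^+)^p\le C\alpha^{(p-1)/14-\kappa}=C\alpha^\kappa .
\]
There are $\alpha^{-3}$ cubes $I\subset I'$, and $2^{-8b(I)}\le C\alpha^4$ for the exceptional ones. So the sum in the statement is at most
\[
 C\Lambda\Big(\alpha^{-3}\eta^p+\alpha^{-3}\alpha^4+\sum_{m\ge8}2^{3m}2^{-8m}\alpha^\kappa\Big)\le C\Lambda\alpha^\kappa .
\]
This is at most $\alpha^{\kappa/2}$ when $\Lambda$ is large.
\end{proof}

\section{Proof of \texorpdfstring{Theorem~\ref{thm:main}}{the main theorem}}

The trace is connected and has more than one point, so its conformal dimension is at least $1$. For the upper bound, it suffices to treat the range $\cX$ of $W$ up to its exit from $B_{1/2}(0)$. Indeed, $W[0,t]\subset\cX$ with probability tending to $1$ as $t\to0$, conformal dimension is monotone, and $W[0,t]$ has the law of a dilate of $W[0,1]$.

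Fix $p\in(1,2)$. Put $\kappa=(p-1)/28$ and $\delta=\kappa/32$. Choose $\eps_0$ as in Lemma~\ref{lem:scales}, and fix a realization of $W$ for which the conclusion of that lemma holds. Then choose $\Lambda$ so large that $\alpha^{1/2}\le\eps_0$ and Lemmas~\ref{lem:filling} and~\ref{lem:energy} apply. By Lemma~\ref{lem:admissible}, we may use the weight $\sigma$ in Lemma~\ref{lem:filling}. Let $D$ be the resulting metric on $\cX$.

For $I\in\cQ_{n\Lambda}$ and $j\in[1,n]_\Z$, let $I_j$ be the ancestor of $I$ in $\cQ_{j\Lambda}$. The set $\cX$ meets at most $8$ cubes of $\cQ_0$. So $n$ applications of Lemma~\ref{lem:energy} give
\[
 \sum_{I\in\cQ_{n\Lambda},\ I\cap\cX\ne\emptyset}\ \prod_{j=1}^n\varrho(I_j)^p\,2^{-8b(I_j)}\le8\alpha^{\kappa n/2}.
\]
By Lemma~\ref{lem:scales}, for large $n$ every cube in this sum satisfies $\sum_jb(I_j)\le\delta\Lambda n$, that is,
\[
 \prod_{j=1}^n2^{-8b(I_j)}\ge\alpha^{\kappa n/4}.
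\]
Each cube of $\cQ_{n\Lambda}$ contains at most $C$ points of $A_n$. The diameter bound in Lemma~\ref{lem:filling} therefore yields, for large $n$,
\[
 \sum_{x\in A_n}\diam_D\big(\cX\cap B_{\alpha^n}(x)\big)^p
 \le CC_\sigma^p\sum_{I\in\cQ_{n\Lambda},\ I\cap\cX\ne\emptyset}\ \prod_{j=1}^n\varrho(I_j)^p
 \le CC_\sigma^p\,\alpha^{\kappa n/4}.
\]
The balls on the left cover $\cX$, and the right side tends to $0$. Hence $(\cX,D)$ has Hausdorff dimension at most $p$. Since $D$ is quasisymmetrically equivalent to the Euclidean metric, the conformal dimension of $\cX$ is almost surely at most $p$. Letting $p\downarrow1$ along a sequence proves Theorem~\ref{thm:main}. \qed

\begin{thebibliography}{MT26b}

\bibitem[BH26]{BH26} J.~B\"aumler and T.~Hutchcroft. On self-similar random quotients of the line. arXiv:2610.39953, 2026.

\bibitem[BHL25]{BHL25} I.~Binder, H.~Hakobyan, and W.-B.~Li. Conformal dimension of the Brownian graph. \emph{Duke Math. J.}, 174(7):1341--1405, 2025.

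\bibitem[BFS82]{BFS82} D.~Brydges, J.~Fr\"ohlich, and T.~Spencer. The random walk representation of classical spin systems and correlation inequalities. \emph{Comm. Math. Phys.}, 83, 1982.

\bibitem[Bur89]{Bur89} K.~Burdzy. Cut points on Brownian paths. \emph{Ann. Probab.}, 17, 1989.

\bibitem[Car13]{Car13} M.~Carrasco Piaggio. On the conformal gauge of a compact metric space. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 46, 2013.

\bibitem[Car14]{Car14} M.~Carrasco Piaggio. Conformal dimension and canonical splittings of hyperbolic groups. \emph{Geom. Funct. Anal.}, 24, 2014.

\bibitem[DW20]{DW20} J.~Ding and M.~Wirth. Percolation for level-sets of Gaussian free fields on metric graphs. \emph{Ann. Probab.}, 48, 2020.

\bibitem[DPR22]{DPR22} A.~Drewitz, A.~Pr\'evost, and P.-F.~Rodriguez. Cluster capacity functionals and isomorphism theorems for Gaussian free fields. \emph{Probab. Theory Related Fields}, 183, 2022.

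\bibitem[DEK50]{DEK50} A.~Dvoretzky, P.~Erd\H{o}s, and S.~Kakutani. Double points of paths of Brownian motion in $n$-space. \emph{Acta Sci. Math. (Szeged)}, 12, 1950.

\bibitem[Dyn84]{Dyn84} E.~B.~Dynkin. Gaussian and non-Gaussian random fields associated with Markov processes. \emph{J. Funct. Anal.}, 55, 1984.

\bibitem[Kin17]{Kin17} K.~Kinneberg. Conformal dimension and boundaries of planar domains. \emph{Trans. Amer. Math. Soc.}, 369, 2017.

\bibitem[KMT76]{KMT76} J.~Koml\'os, P.~Major, and G.~Tusn\'ady. An approximation of partial sums of independent RV's, and the sample DF. II. \emph{Z. Wahrsch. Verw. Gebiete}, 34, 1976.

\bibitem[KR97]{KR97} P.~Koskela and S.~Rohde. Hausdorff dimension and mean porosity. \emph{Math. Ann.}, 309, 1997.

\bibitem[Law96a]{Law96a} G.~F.~Lawler. Hausdorff dimension of cut points for Brownian motion. \emph{Electron. J. Probab.}, 1, 1996.

\bibitem[Law96b]{Law96b} G.~F.~Lawler. Cut times for simple random walk. \emph{Electron. J. Probab.}, 1, 1996.

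\bibitem[LL10]{LL10} G.~F.~Lawler and V.~Limic. \emph{Random walk: a modern introduction}. Cambridge University Press, 2010.

\bibitem[Lup16]{Lup16} T.~Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.}, 44, 2016.

\bibitem[LW18]{LW18} T.~Lupu and W.~Werner. The random pseudo-metric on a graph defined via the zero-set of the Gaussian free field on its metric graph. \emph{Probab. Theory Related Fields}, 171, 2018.

\bibitem[MT10]{MT10} J.~M.~Mackay and J.~T.~Tyson. \emph{Conformal dimension: theory and application}. American Mathematical Society, 2010.

\bibitem[MT26a]{MT26a} J.~Miller and Y.~Tian. The conformal dimension of the Brownian sphere is two. arXiv:2603.24473, 2026.

\bibitem[MT26b]{MT26b} J.~Miller and Y.~Tian. The conformal dimension of the Brownian tree is one. arXiv:2604.25769, 2026.

\bibitem[MP10]{MP10} P.~M\"orters and Y.~Peres. \emph{Brownian motion}. Cambridge University Press, 2010.

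\bibitem[Pan89]{Pan89} P.~Pansu. Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.}, 14, 1989.

\bibitem[RS21]{RS21} E.~Rossi and V.~Suomala. Fractal percolation and quasisymmetric mappings. \emph{Int. Math. Res. Not.}, 2021.

\bibitem[Shi26]{Shi26} D.~Shiraishi. Graph distance and percolation dimension of three-dimensional Brownian motion. arXiv:2610.32137, 2026.

\bibitem[TV80]{TV80} P.~Tukia and J.~V\"ais\"al\"a. Quasisymmetric embeddings of metric spaces. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.}, 5, 1980.

\bibitem[Wer16]{Wer16} W.~Werner. On the spatial Markov property of soups of unoriented and oriented loops. In \emph{S\'eminaire de Probabilit\'es XLVIII}, pages 481--503. Springer, 2016.

\end{thebibliography}

\end{document}
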